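# Between Sobolev and Poincaré without independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X,X'$ be independent vectors with a log-concave law $\mu$ on $R^n$, and let $\Lambda(\theta)=\ln Ee^{\langle\theta,X-X'\rangle}$. Suppose that $\Lambda(\theta)\le\sum_i(e^{\theta_i^2}-1)$; any isotropic system of directions may replace the coordinates here. We prove that, with a universal constant $C$,
$$
Ent_\mu(e^f)\le\int\big(\Lambda(3\nabla f)+C|\nabla f|^2\big)e^f\,d\mu .
$$
It follows that, for $1<r\le 2$, every log-concave measure whose linear functionals obey the Laplace transform bound of the density $c_r^n\exp(-\sum|x_i|^r)$ satisfies Talagrand's two-level concentration inequality, with constants independent of $n$. We also prove the Latała–Wojtaszczyk infimum convolution conjecture for the above measures whenever $\Lambda$ grows at least quadratically along rays. The conjecture in full generality is not settled.

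&nbsp;

We first fix the terminology. Throughout, $\mu$ is a log-concave probability measure with a density on $R^n$, and $\Lambda$ is as in the abstract. The function $\Lambda$ is even and convex, and it dominates the log-Laplace transform of $X-EX$. We write $|\cdot|$ for the Euclidean and Hilbert–Schmidt norms, $\gamma_s$ for the law ${\cal N}(0,s\,Id)$, and $\varphi^*$ for the Legendre transform. We put $(g\,\Box\,\varphi)(x)=\inf_y\,(g(y)+\varphi(x-y))$. The letters $C,c$ denote universal constants.

**Definition 1.** We call $\mu$ *$B$-tame* if there is a finite measure $\varrho$ on the unit ball of $R^n$ such that for all $\theta$
$$
\int\langle\theta,v\rangle^2\varrho(dv)\le|\theta|^2\quad\text{and}\quad \Lambda(\theta)\le\int\big(e^{B^2\langle\theta,v\rangle^2}-1\big)\varrho(dv).
$$

This condition involves linear functionals only. With $\varrho=\sum\delta_{e_i}$ and a universal $B$, it holds as soon as $\Lambda$ is at most the corresponding function for the density proportional to $\exp(-\sum|x_i|\sqrt{\ln(e+|x_i|)})$. So the tails may be almost exponential.

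**Definition 2.** For a probability measure $\nu=e^f\mu$ let $H(\nu)=E_\nu f$ be its relative entropy, and let $Var_\nu(\nabla f)=E_\nu|\nabla f-E_\nu\nabla f|^2$. We say that

* $\mu$ satisfies $LS(\lambda,K)$ if $H(\nu)\le E_\nu\Lambda(\lambda\nabla f)+K\,Var_\nu(\nabla f)$ whenever $f$ is bounded and Lipschitz;
* $(\mu,\varphi)$ has property $(\tau)$ if $\int e^{g\Box\varphi}d\mu\int e^{-g}d\mu\le1$ for all bounded Lipschitz $g$;
* a symmetric $\mu$ satisfies $IC(\beta)$ if $(\mu,\Lambda_\mu^*(\cdot/\beta))$ has property $(\tau)$, where $\Lambda_\mu=\Lambda/2$ is its log-Laplace transform.

Property $(\tau)$ is due to Maurey [M], and it gives $\mu(A+\{\varphi\le t\})\ge1-e^{-t}/\mu(A)$. Concentration between the exponential and Gaussian rates is well understood for product measures, by tensorization ([T], [BL], [LO], [GGM]; see also [BS]). Latała and Wojtaszczyk [LW] conjectured that independence is irrelevant, in the sense that every symmetric log-concave measure satisfies $IC(C)$. They proved this for product measures and $\ell_p$-balls.

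Three consequences of that conjecture have recently been established: the Kannan–Lovász–Simonovits conjecture ([BKL], building on work of Song and Zhang; see also [BK]), the comparison of weak and strong moments [Z], and Bizeul's conjecture that subgaussian log-concave measures satisfy a dimension-free logarithmic Sobolev inequality [O]. These results concern Euclidean gradients or moments of norms. The following theorem measures the gradient of an arbitrary function by $\Lambda$ itself. It contains the result of [O], which we do not use.

**Theorem 1.** *Every $B$-tame log-concave measure satisfies $LS(3,CB^2)$.*

We draw the consequences first, using the method of Bobkov, Gentil and Ledoux [BGL].

**Lemma 1.** *Let ${\cal G}$ be finite, convex and superlinear, and let $w_0$ be bounded and Lipschitz. Put $w_t=w_0\Box(t{\cal G})^*$ and $a_t=a_0+t$. If $Ent_\mu(e^{a_tw_t})\le a_t^2\int{\cal G}(\nabla w_t)e^{a_tw_t}d\mu$ for $t\in[0,T]$, then $a_t^{-1}\ln\int e^{a_tw_t}d\mu$ is non-increasing on $[0,T]$.*

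**Proof.** The function is continuous, its value at $a_t=0$ being $\int w_td\mu$. Since $\partial_tw_t=-{\cal G}(\nabla w_t)$ almost everywhere, its derivative is the left side minus the right side of the assumed inequality, divided by $a_t^2\int e^{a_tw_t}d\mu$. $\Box$

**Corollary 1.** *Let $\mu$ be $B$-tame, and let $\Gamma$ be a finite convex function with $\Lambda(t\theta)\le t^2\Gamma(\theta)$ for $t\in[0,1]$. Put ${\cal G}(\theta)=\Gamma(3\theta)+CB^2|\theta|^2$. Then $(\mu,(2{\cal G})^*)$ has property $(\tau)$.*

**Proof.** Use Theorem 1 and Lemma 1 with $a_0=-1$ and $T=2$. $\Box$

**Corollary 2.** *Let $1<r\le2$ and $q=r/(r-1)$. If $\Lambda(\theta)\le\sum_i(\theta_i^2+|\theta_i|^q)$, then for every Borel set $A$ and every $t>0$*
$$
\mu\big(A+C\sqrt{qt}\,B_2^n+Ct^{1/r}B_r^n\big)\ge1-e^{-t}/\mu(A).
$$

**Proof.** The measure is $\sqrt{2q}$-tame. Apply Corollary 1 with $\Gamma(\theta)=\sum_i(\theta_i^2+|\theta_i|^q)$. $\Box$

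**Corollary 3.** *Let $\mu$ be symmetric and isotropic, and suppose that $\Lambda(t\theta)\le t^2\Lambda(\beta\theta)$ for $t\in[0,1]$.*

* *If $\mu$ is $B$-tame, then it satisfies $IC(CB\beta)$.*
* *If $\mu$ is unconditional and $\Lambda(t\theta)\le t^\kappa\Lambda(\theta)$ for $t\ge1$, then it satisfies $IC(C_\kappa\beta)$, where $C_\kappa$ depends only on $\kappa$.*

**Proof.** Expanding at $0$ gives $B\ge1$ and $|\theta|^2\le\Lambda(\beta\theta)$. So in Corollary 1, with $\Gamma=\Lambda(\beta\,\cdot)$, we have $2{\cal G}(\theta)\le\Lambda_\mu(CB\beta\theta)$. This proves the first part.

In the unconditional case $\Lambda(\theta)\le C|\theta|^2$ when $\max|\theta_i|\le c$, by Bobkov and Nazarov [BN]. Write $\theta=\sum_{j\ge0}\theta^j$, where $\theta^0$ collects the coordinates of modulus at most $c$, and $\theta^j$ those of modulus in $(c2^{j-1},c2^j]$. Then
$$
\Lambda(\theta)\le\sum_j2^{-j-1}\Lambda(2^{j+1}\theta^j)\le\sum_j2^{(2j+1)\kappa}\Lambda(2^{-j}\theta^j)\le C_\kappa\sum_i(\theta_i^2+|\theta_i|^{2\kappa}).
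$$
Hence $\mu$ is tame with a constant depending only on $\kappa$. $\Box$

Apart from classical facts, the proof of Theorem 1 relies on two results.

**(A)** ([BKL], Theorem 1.1) Every isotropic log-concave measure satisfies the Poincaré inequality with a universal constant $C_P$.

**(B)** (The above-tangent inequality, see [CGH].) Let $\psi$ and $\varphi$ be smooth functions on $R^k$ whose Hessians lie between two positive multiples of $Id$. Suppose that $\pi=e^{-\psi}dx$ is a probability measure and that $\varphi$ is a translate of an even function. Let $\nu_0=e^f\pi$ with $f$ smooth and Lipschitz, and let $H(\nu_1|\pi)<\infty$. If the coupling $(X_0,X_1)$ of $\nu_0,\nu_1$ minimizes $E\varphi(X_0-X_1)$, then
$$
H(\nu_0|\pi)-H(\nu_1|\pi)\le E\langle\nabla f(X_0),X_0-X_1\rangle-E\big[\psi(X_1)-\psi(X_0)-\langle\nabla\psi(X_0),X_1-X_0\rangle\big].
$$
(The terms containing $\psi$ cancel, and the remaining inequality is invariant under translations of $\nu_1$. So the case of even $\varphi$ suffices.)

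**Definition 3.** We call $\mu=e^{-\psi}dx$ *regular* if $\psi$ is as in (B). A probability measure $\nu=e^f\mu$ is *$S$-smooth* if $f$ and all its derivatives are bounded and $\nabla^2f\le S^{-1}Id$. We then put
$$
F_S(\nu)=Var_\nu(\nabla f)+S\,E_\nu|\nabla^2f|^2 .
$$

For regular $\mu$ the function $\Lambda$ is smooth with bounded Hessian. Hence both sides of $LS(\lambda,K)$ are continuous in $e^{f/2}\in H^1(\mu)$. It therefore suffices to verify this inequality for smooth bounded Lipschitz $f$, and it then holds whenever $e^{f/2}\in H^1(\mu)$.

The theorem comes from the next two propositions, which together show that a large constant $K$ can always be lowered.

**Proposition 1.** *Let $\mu$ be regular, $\lambda,S>0$ and $m\ge1$. Suppose that every $S$-smooth $\nu$ satisfies*
$$
H(\nu)\le E_\nu\Lambda(\lambda\nabla f)+mS\,F_S(\nu).
$$
*Then $\mu$ satisfies $LS((1+1/m)^2\lambda,\,10mS)$.*

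**Proposition 2.** *There is a universal $m_0$ with the following property. Let $\mu$ be regular and $1$-tame, and let it satisfy $LS(\lambda,K)$ with $\lambda\le3$. Let $m\ge m_0$ be a power of two with $m^{1000}\le K$. Put $S=K/m^2$ and $\lambda_1=\lambda/(1-1/m)$. Then every $S$-smooth $\nu$ satisfies*
$$
H(\nu)\le E_\nu\Lambda(\lambda_1\nabla f)+mS\,F_S(\nu).
$$

**Proof of Theorem 1.** Assume first that $\mu$ is regular and $1$-tame, with $\nabla^2\psi\ge\delta\,Id$. Apply (B) with the quadratic cost, $\nu_0=\nu$ and $\nu_1=\pi=\mu$. With $b=E_\nu\nabla f$ and $v=X_0-X_1$ we get
$$
H(\nu)\le\langle b,Ev\rangle+E\big[\langle\nabla f-b,v\rangle-\tfrac\delta2|v|^2\big]\le\tfrac12\big(H(\nu)+\Lambda(2b)\big)+\tfrac1{2\delta}Var_\nu(\nabla f).
$$
The second step uses the Gibbs variational inequality. By Jensen's inequality, $LS(2,1/\delta)$ holds.

Let $K$ exceed a large universal constant $K_*$, and let $m$ be the largest power of two with $m^{1000}\le K$. By the two propositions, $LS(\lambda,K)$ with $\lambda\le3$ implies $LS((1+4/m)\lambda,K/2)$. We iterate until $K\le K_*$. The successive numbers $4/m$ have sum at most $CK_*^{-1/1000}$, so $\lambda$ stays below $5/2$. Thus $LS(5/2,K_*)$ holds. By scaling, regular $B$-tame measures satisfy $LS(5/2,K_*B^2)$.

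In general, let $\mu_\delta=z_\delta^{-1}e^{-\delta|x|^2}(\mu*\gamma_\delta)$, where $z_\delta\le1$ is the normalizing constant. These measures are regular and tend to $\mu$ in total variation, and $z_\delta\to1$. Since $z_\delta^{-2}(\cosh t-1)\le\cosh(t/z_\delta)-1$, the function $\Lambda$ of $\mu_\delta$ is at most $\Lambda(\theta/z_\delta)+\delta|\theta/z_\delta|^2$. So $\mu_\delta$ is $2B$-tame for small $\delta$, with the measure $\frac12(\varrho+\sum\delta_{e_i})$. It remains to let $\delta\to0$. $\Box$

We prove Proposition 1 now. The proof of Proposition 2 occupies the rest of the paper.

**Proof of Proposition 1.** Put $\mu'=\mu*\gamma_S$. Let $g$ be bounded and Lipschitz, with $g-|x|^2/(4S)$ concave. We claim that for every $b\in R^n$
$$
Ent_{\mu'}(e^g)\le\int\Big(\Lambda(\lambda\nabla g)+2mS|\nabla g-b|^2+\frac S2|\nabla g|^2\Big)e^gd\mu'.\tag{1}
$$
Assume $\int e^gd\mu'=1$, and let $e^f=e^g*\gamma_S$. Let $\pi_x$ be the probability measure with density proportional to $\exp(g(y)-|y-x|^2/(2S))$. Its covariance is at most $2S\,Id$, by the Brascamp–Lieb inequality. We have
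$$
\nabla f(x)=E_{\pi_x}\nabla g,\qquad\nabla^2f(x)=S^{-2}Cov_{\pi_x}(y)-S^{-1}Id=S^{-1}Cov_{\pi_x}(\nabla g,y).
$$
So $e^f\mu$ is $S$-smooth and $S|\nabla^2f(x)|^2\le2Var_{\pi_x}(\nabla g)$. This gives $F_S(e^f\mu)\le2\int|\nabla g-b|^2e^gd\mu'$. The Gaussian logarithmic Sobolev inequality gives
$$
Ent_{\mu'}(e^g)\le Ent_\mu(e^f)+\frac S2\int|\nabla g|^2e^gd\mu'.
$$
Now (1) follows from the hypothesis and Jensen's inequality.

Next fix any $\nu=e^f\mu$ with $f$ smooth, bounded and Lipschitz. Put $b=E_\nu\nabla f$, $\tau=1/m$, $a=1+\tau$, and
$$
{\cal G}(\theta)=\Lambda(a\lambda\theta)+2mS|\theta-b|^2+\tfrac S2|\theta|^2,\qquad{\cal G}_0(\theta)=\tau{\cal G}(\theta)+2S|\theta-b|^2,\qquad\varphi={\cal G}_0^* .
$$
For any bounded Lipschitz $g$, let $w_0=g\,\Box\,(\langle b,\cdot\rangle+|\cdot|^2/(8S))$. Then $w_0\le g$. For $w_t=w_0\Box(t{\cal G})^*$, the function $w_t-|x|^2/(8S)$ is concave, and $w_\tau=g\Box\varphi$. For $t\le\tau$ we may apply (1) to $(1+t)w_t$ and $(1+t)b$. Lemma 1 for $\mu'$ then yields
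$$
a^{-1}\ln\int e^{a(g\Box\varphi)}d\mu'\le\ln\int e^gd\mu' .
$$
Let $T_\varphi$ denote the transportation cost. By Kantorovich duality, the minimax theorem and the Gibbs inequality, every probability measure $\alpha$ satisfies
$$
\inf_\beta\big[H(\beta|\mu')+T_\varphi(\alpha,\beta)\big]=\sup_g\Big[\int g\Box\varphi\,d\alpha-\ln\int e^gd\mu'\Big]\le a^{-1}H(\alpha|\mu').\tag{2}
$$

Let $\pi=\mu\otimes\gamma_S$ and $\nu_0=\nu\otimes{\cal N}(aSb,S\,Id)$. Let $\alpha$ be the image of $\nu_0$ under $(x,z)\mapsto x+z$. Then
$$
H(\alpha|\mu')\le H(\nu_0|\pi)=H(\nu)+a^2S|b|^2/2 .
$$
Given $\beta$ of finite entropy, let $\nu_1$ have the density $\frac{d\beta}{d\mu'}(x+z)$ with respect to $\pi$. Thus $H(\nu_1|\pi)=H(\beta|\mu')$.

Apply (B) with the cost $\varphi(v+v')+\varepsilon|v'|^2$, where $(v,v')$ is the displacement. Every coupling of $\alpha,\beta$ lifts to a coupling of $\nu_0,\nu_1$. Hence the optimal one has $E\varphi(v+v')\le T_\varphi(\alpha,\beta)+O(\varepsilon)$, and
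$$
\begin{aligned}
H(\nu_0|\pi)-H(\beta|\mu')&\le E\Big[\langle\nabla f,v+v'\rangle+\langle ab-\nabla f,v'\rangle-\frac{|v'|^2}{2S}\Big]\\
&\le T_\varphi(\alpha,\beta)+E_\nu{\cal G}_0(\nabla f)+\frac S2E_\nu|ab-\nabla f|^2+O(\varepsilon).
\end{aligned}
$$
Let $\varepsilon\to0$ and use (2). We obtain
$$
\frac\tau aH(\nu)+\frac S2a\tau|b|^2\le\tau E_\nu\Lambda(a\lambda\nabla f)+\frac S2(\tau+\tau^2)|b|^2+5S\,Var_\nu(\nabla f).
$$
The terms with $|b|^2$ cancel. Since $a\Lambda(\theta)\le\Lambda(a\theta)$, the proposition follows. $\Box$

For Proposition 2 we decompose $\nu$ by conditioning on noisy observations, in the spirit of stochastic localization ([E], [EM]).

For a random vector or matrix write $\|\xi\|=(E|\xi|^2)^{1/2}$. Let $|\cdot|_{op}$ be the operator norm and $|\cdot|_1$ the sum of singular values. Mutual information is denoted by $I$, and the chain rule and the data processing inequality are used freely. We say that $W$ is *generated from* $V$ if it is obtained from $V$ by a Markov kernel, with fresh randomness. The letters $G,Z$, with or without indices, denote standard Gaussian vectors.

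Suppose that $G$ is independent of $\omega$, that $T$ is a matrix depending on $\omega$, and that $Z$ is independent of $(\omega,\omega',G,R,U)$. We shall use the standard estimates
$$
\|E[G|\omega,W]\|^2\le2I(G;W|\omega),\tag{3}
$$
$$
I(U;\,TG+R+\sigma Z\,|\,\omega,\omega')\le\sigma^{-1}E|T|_1+\sigma^{-2}\|R\|^2,\tag{4}
$$
$$
\|U-E[U|U+\sigma Z]\|^2\le2\sigma^2I(U;U+\sigma Z).\tag{5}
$$
The first follows from the Gibbs inequality, and the third from the I-MMSE formula [GSV]. For the second, Gaussian vectors maximize entropy, so the left side is at most
$$
\tfrac12E\ln\det\big(Id+2\sigma^{-2}TT^T+2\sigma^{-2}E[RR^T|\omega]\big).
$$
Then use $\ln\det(Id+M+M')\le\ln\det(Id+M)+\mathrm{tr}\,M'$ for $M,M'\ge0$, and $\ln(1+2x^2)\le2x$.

**Lemma 2.** *Let $X$ be an isotropic log-concave vector in $R^n$, and let $M$ be an $n\times d$ matrix with $|M|_{op}\le c$. Then $X$ can be coupled with a standard Gaussian vector $G$ in $R^d$ so that*
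$$
\|E[X|G]-MG\|\le C|M|_{op}|M| .
$$

**Proof.** Observe $tX+B'_t$, where $B'$ is an independent Brownian motion. Let $a_t$ and $\Sigma_t$ be the conditional mean and covariance of $X$. Then $a_t=\int_0^t\Sigma_r\,dB_r$ for a Brownian motion $B$ of the observation filtration ([E], [EM]), and
$$
E\int_0^t\Sigma_r^2\,dr=Cov(a_t)=Id-E\Sigma_t .
$$
For a unit vector $v$ let $\phi=\langle a_t,v\rangle$. Gaussian integration by parts gives $E|\nabla_xE[\phi|X]|^2\le t\,Var(\phi)$. So by (A),
$$
Var(\phi)=Cov(\langle X,v\rangle,E[\phi|X])\le(C_Pt\,Var(\phi))^{1/2},
$$
that is, $Cov(a_t)\le C_Pt\,Id$. Fix $t=1/(2C_P)$. Then $\Gamma:=t^{-1/2}E\int_0^t\Sigma_r\,dr\ge\frac12\sqrt t\,Id$.

Write $\Gamma^{-1}M=\rho D$ with $|D|_{op}=1$. Here $\rho\le C|M|_{op}\le1$. Let $\beta=D^TB+(Id-D^TD)^{1/2}B''$, with a further independent Brownian motion $B''$. Put $G_0=\beta_t/\sqrt t$ and $\chi=E[X|G_0]=E[a_t|G_0]$. The vector $\chi$ has mean zero, and its first Hermite component is $\Gamma DG_0$. Writing $\chi=\int_0^t\Psi_r\,d\beta_r$, we get
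$$
\|\chi\|^2=E\langle\chi,a_t\rangle=E\int_0^t\langle\Psi_r,\Sigma_rD\rangle\,dr\le\|\chi\|\,|D| .
$$
Finally let $G=\rho G_0+\sqrt{1-\rho^2}\,G_1$, with $G_1$ independent. Conditioning on $G$ multiplies the $k$-th Hermite component of $\chi$ by $\rho^k$. Hence $\|E[X|G]-MG\|\le\rho^2|D|=\rho|\Gamma^{-1}M|$. $\Box$

The next notion is the minimizer from Shannon's rate–distortion theory.

**Definition 4.** A *$\sigma$-sketch* of a square integrable random vector $V$ is a random vector $W$, generated from $V$, which minimizes $\|V-W\|^2+\sigma^2I(V;W)$.

Sketches exist by tightness and lower semicontinuity. Minimality forces $W=E[V|W]$.

**Lemma 3.** *Let $W$ be a $\sigma$-sketch of $V$, let $W'$ be any random element, and put $\hat V=E[V|W,W']$. Then*

* (i) $\|\hat V-W\|^2\le\sigma^2I(V;W'|W)$;
* (ii) $\sigma^2\big(I(V;W)-I(V;W')\big)\le\|\hat V-E[V|W']\|^2$.

*If $W$ and $W'$ are conditionally independent given $V$, then the right side of* (i) *is at most $\sigma^2I(V;W')$, and*

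* (iii) $\sigma^2I(V;W|W')\le2E\langle W,V-E[V|W']\rangle$.

**Proof.** For (i) and (ii), compare $W$ with the competitors $\hat V$ and $E[V|W']$. For (iii), generate $\tilde W$ from $W'$ using the conditional law of $W$ given $W'$. (Resampling of this kind is also used in [Z].) Then
$$
I(V;\tilde W)\le I(W';W)=I(V;W)-I(V;W|W'),
$$
while $\|V-\tilde W\|^2-\|V-W\|^2$ equals the right side of (iii). $\Box$

For $j\in{\bf Z}$ put $\sigma_j=2^{-j}$. To a square integrable vector $U$ we attach a $\sigma_j$-sketch $U_j$ of $U$, and a $\sigma_j$-sketch $W_j$ of $V_j=U+\sigma_jZ/16$, where $Z$ is independent. We put $I_j=I(U;U_j)$ and $e_j=\sigma_j^2I_j$.

**Lemma 4.** *The sequence $I_j$ is non-decreasing, and*

* (i) $\sum_je_j\le\frac43\|U\|^2$, *and* $\|U_j-U_i\|\le2\sigma_i\sqrt{I_j}$ *for* $i<j$;
* (ii) $I(V_j;W_j)\le\frac43I_{j+2}$, *and* $\|W_j-U_{j+2}\|\le2\sigma_j\sqrt{I_{j+2}}$;
* (iii) $\|U-U_{k-3}\|^2\le96\sum_{j\ge k}\sigma_j^2I(U;W_j)$ *for every* $k$.

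**Proof.** Let $\phi_j=\|U-U_j\|^2+e_j$ be the minimal value in Definition 4. Comparing $U_j$ with $U_{j+1}$ gives
$$
\tfrac34e_j\le\phi_j-\phi_{j+1}\le3e_{j+1}.
$$
In particular $I_j\le I_{j+1}$. Moreover $\phi_j\le\|U\|^2$, and quantizing $U$ shows that $\phi_j\to0$ as $j\to\infty$. This gives the first claim of (i), and also
$$
\|U-U_j\|^2\le3\sum_{i>j}e_i.\tag{6}
$$
The second claim of (i) follows from Lemma 3(i), applied to both sketches.

Write $\sigma=\sigma_j$, $V=V_j$ and $J=I(V;W_j)$. Let a hat denote conditional expectation given $(W_j,U_i)$. By (3), $\|\hat Z\|^2\le2J$.

Take $i=j+2$. Lemma 3(i) for $U$ gives
$$
\|\hat V-U_{j+2}\|\le\frac\sigma4\sqrt J+\frac\sigma{16}\sqrt{2J}\le\frac\sigma2\sqrt J .
$$
Since $E[V|U_{j+2}]=U_{j+2}$, Lemma 3(ii) gives $J-I_{j+2}\le J/4$. Lemma 3(i) gives $\|\hat V-W_j\|\le\sigma\sqrt{I_{j+2}}$. This proves (ii).

Take $i=j-2$. We have $\hat U-E[U|W_j]=\hat V-W_j-\frac\sigma{16}(\hat Z-E[Z|W_j])$. Lemma 3(ii) for $U$ and Lemma 3(i) for $V$ give
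$$
e_{j-2}-16\sigma^2I(U;W_j)\le2\sigma^2I_{j-2}+\frac{\sigma^2J}{64}\le\frac18e_{j-2}+\frac13e_{j+2}.
$$
Sum over $j\ge k$ and use (6). $\Box$

From here on we work under the assumptions of Proposition 2, and suppose that its conclusion fails for an $S$-smooth $\nu=e^f\mu$. Let $X$ now have the law $\nu$. Put
$$
\theta=\nabla f(X),\qquad p=H(\nu),\qquad F=F_S(\nu),\qquad s=K/m^4,\qquad u=K/m^{14}.
$$
Our supposition reads
$$
p>E\Lambda(\lambda_1\theta)+KF/m.\tag{7}
$$
On the other hand, $LS(\lambda,K)$ gives $p\le(1-1/m)E\Lambda(\lambda_1\theta)+KF$. Therefore
$$
0<p\le mKF.\tag{8}
$$

The first lemma bounds the information which an observation carries about $X$ by the information which it carries about a small Gaussian perturbation of $X$.

**Lemma 5.** *Let $X,G,Z_0,Z$ be independent. Let $\Xi(y,z)$ be a smooth vector-valued function, affine in $z$, whose coefficients are bounded and have bounded derivatives. Let $W$ be generated from $\Xi(X+\sqrt uG,Z_0)+\sigma Z$. With $\partial_v$ the derivative in $y$, put*
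$$
\rho_v=\big(E\big[|\partial_v\Xi(X+\sqrt uG,Z_0)|^4\,\big|\,X\big]\big)^{1/2},\qquad\Delta(\sigma)=E\int\min(1,u\rho_v/\sigma^2)^{3/2}\varrho(dv).
$$
*Then*
$$
KF/m+I(X;W)\le2K\|\theta-E[\theta|W]\|^2+6m^{14}I(G;W|X)+\Delta(\sigma)/K .
$$

**Proof.** The conditional law of $X$ given $W=w$ has the form $\nu_w=(h_w*\gamma_u)\nu$. Let $\zeta=\nabla\ln(h_W*\gamma_u)(X)$. Differentiate $E[\phi(W)|X=x]$ in $x$, for bounded $\phi$, putting the derivative either on the density of $G$ or on that of $Z$. This gives two formulas:
$$
\langle\zeta,v\rangle=u^{-1/2}E[\langle G,v\rangle|X,W]=\sigma^{-1}E[\langle\partial_v\Xi,Z\rangle|X,W].\tag{9}
$$
Apply $LS(\lambda,K)$ to $\nu_w$ and average over $w$. Since $\lambda(\theta+\zeta)=(1-\frac1m)\lambda_1\theta+\frac1m(m\lambda\zeta)$, we get
$$
p+I(X;W)\le E\Lambda(\lambda_1\theta)+E\Lambda(3m\zeta)+2K\|\theta-E[\theta|W]\|^2+2K\|\zeta\|^2.\tag{10}
$$

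Let $t=3m\langle\zeta,v\rangle$ with $|v|\le1$. By (9) and Jensen's inequality,
$$
E[e^{4t^2}|X]\le2,\qquad E[t^4|X]\le Cm^4u^{-2}\min(1,u\rho_v/\sigma^2)^2 .
$$
Use tameness, the bound $e^{t^2}-1\le t^2+|t|^3e^{t^2}$, and Hölder's inequality. Then
$$
E\Lambda(3m\zeta)\le9m^2\|\zeta\|^2+Cm^3u^{-3/2}\Delta(\sigma)\le K\|\zeta\|^2+\Delta(\sigma)/K .
$$
Finally $\|\zeta\|^2\le2u^{-1}I(G;W|X)$ by (3) and (9). Insert these bounds in (10) and use (7). $\Box$

Let $Y=X+\sqrt s\,G'$, with $G'$ independent. The conditional law of $X$ given $Y$ has a potential with Hessian at least $(s^{-1}-S^{-1})Id\ge(2s)^{-1}Id$. So this law is log-concave and satisfies the Poincaré inequality with constant $2s$. In particular its covariance $\Sigma=\Sigma(Y)$ is at most $2s\,Id$.

Put $\bar\Sigma=E[\Sigma|X]$. Let $P=P(X)$ be the spectral projection of $\bar\Sigma$ corresponding to $[u,\infty)$. The next lemma shows that Gaussian vectors in the range of $P$ are much harder to predict than (3) suggests.

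**Lemma 6.** *Let $\omega$ be a random element which determines $X$, and let $G$ be independent of $\omega$. Let $A=A(\omega)$ be a matrix with $A=PA$ and $|A|_{op}\le h$. If $I(\omega,G;W)\le N$, then*
$$
\|E[AG|W]\|^2\le m^{-200}\big(h^2(N+p)+\|A\|^2\big).
$$

**Proof.** We may assume that $h=1$, that $G'$ is independent of $(\omega,G)$, and that $W$ is generated from $(\omega,G)$. Let $M=K^{1/3}\Sigma^{1/2}\bar\Sigma^{-1}A$. Then
$$
|M|_{op}\le K^{1/3}\sqrt{2s}/u\le c,\qquad\|M\|\le K^{1/3}u^{-1/2}\|A\| .
$$
Conditionally on $(\omega,Y)$, let $X_1$ and $X_2$ have the conditional law of $X$ given $Y$. Take $X_2$ independent of $G$. Couple the isotropic normalization of $X_1$ with $G$ by Lemma 2, using the matrix $M$. Averaging over $Y$, we obtain
$$
K^{-1/3}E[X_1-X_2|\omega,G]=AG+\eta,\qquad\|\eta\|\le CK^{1/3}su^{-3/2}\|A\|=Cm^{17}K^{-1/6}\|A\| .
$$

Put $\xi=E[AG|W]$. Each $X_i$ has the law $\nu$, and $I(X_i;W)\le N$. So the conditional law of $X_i$ given $W$ has average entropy at most $N+p$ relative to $\mu$. The Gibbs inequality yields
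$$
\tfrac12E\langle\xi,X_1-X_2\rangle\le2\big(N+p+E\Lambda(\xi/2)\big).
$$
By Jensen's inequality and tameness, $E\Lambda(\xi/2)\le E\Lambda(AG/2)\le C\|A\|^2$. Hence
$$
\|\xi\|^2=E\langle\xi,AG\rangle\le CK^{-1/3}(N+p+\|A\|^2)+\|\xi\|\,\|\eta\| .
$$
The assertion follows, because $Cm^{34}K^{-1/3}\le m^{-200}$. $\Box$

Fix the integer $k$ for which $\frac14<m^4KF\sigma_k^2\le1$. By (8), $\sigma_k^2p\le1$. The number of scales that matter may depend on $n$, so we need an estimate summed over all of them.

**Lemma 7.** *Let $\omega$ and $G$ be as in Lemma 6. Let $U=U^0(\omega)+A(\omega)G+R$, where $A=PA$, $\|A\|\le1$ and $\|U\|\le1$. Then the sketches $W_j$ attached to $U$ satisfy*
$$
\sum_{j\ge k}\sigma_j^2I(U;W_j|\omega)\le C\big(m\|R\|^2+m^{-20}\big).
$$

**Proof.** Put $L=m^{20}=2^l$. Let $R_i$ be $\sigma_i$-sketches of $R$, and let $\Omega=(\omega,G,R,(R_i)_i,Z)$. Fix $j\ge k$ and write $\sigma=\sigma_j$. Split $A=A^++A^\circ+A^-$ according to whether the singular values exceed $L\sigma$, lie in $(L^{-3}\sigma,L\sigma]$, or are at most $L^{-3}\sigma$. Define
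$$
T=A^+G+R_{j+3l}-R_j+\sigma Z/16,\qquad{\cal F}=(\omega,R_j,T),
$$
$$
\xi=A^\circ G+A^-G+R-R_{j+3l},\qquad\xi'=\xi-E[\xi|{\cal F}].
$$
Since $V_j-\xi$ is a function of ${\cal F}$, we have $V_j-E[V_j|{\cal F}]=\xi'$. The chain rule gives
$$
I(U;W_j|\omega)\le I(R;R_j)+I(U;T|\omega,R_j)+I(V_j;W_j|{\cal F}).
$$
Hence, by (4) and Lemma 3(iii),
$$
\sigma^2I(U;W_j|\omega)\le\sigma^2I(R;R_j)+16\sigma E|A^+|_1+256\|R_{j+3l}-R_j\|^2+2E\langle W_j,\xi'\rangle.\tag{11}
$$
By Lemma 4(i) for $R$, used for consecutive indices, the first and third terms sum over $j$ to at most $Cl^2\|R\|^2\le Cm\|R\|^2$. A singular value $x$ occurs in $A^+$ only if $\sigma_j<x/L$, so the second terms sum to at most $C/L$.

It remains to bound the last term. We claim that whenever $I(\Omega;W')\le N$,
$$
\|E[\xi'|W']\|\le CL\sigma\sqrt N,\tag{12}
$$
$$
\|E[\xi'|W']\|\le CL^{-3}\big(\sigma\sqrt{N+p}+L^{-1}\|A^\circ\|\big).\tag{13}
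$$
Consider first $\xi$ in place of $\xi'$. By (3) and Lemma 3(i), the parts $A^-G$ and $R-R_{j+3l}$ contribute at most $CL^{-3}\sigma\sqrt N$. For $A^\circ G$, use (3) to get (12) and Lemma 6 to get (13). Next generate $\tilde W$ from ${\cal F}$, using the conditional law of $W'$ given ${\cal F}$. Then $I(\Omega;\tilde W)\le N$, and $E[\xi|\tilde W]$ has the same law as $E[E[\xi|{\cal F}]\,|W']$. This proves the claim.

We have $I(\Omega;U_i,U_{i-1})\le2I_i$ and $\|U_i-U_{i-1}\|\le4\sqrt{e_i}$. Also $I_i\to0$ as $i\to-\infty$, so $E\langle U_i,\xi'\rangle\to0$ by (12). Telescoping and using (12), we get
$$
E\langle U_{j-2l},\xi'\rangle\le CL\sum_{i\le j-2l}2^{i-j}e_i .
$$
By Lemma 4, $\|W_j-U_{j-2l}\|\le CL^2\sqrt{e_{j+2}}$ and $I(\Omega;W_j,U_{j-2l})\le3I_{j+2}$. So (13) gives
$$
E\langle W_j-U_{j-2l},\xi'\rangle\le CL^{-1}\big(e_{j+2}+\sigma_j^2p+L^{-2}\|A^\circ\|^2\big).
$$
Each singular value occurs in $A^\circ$ for at most $4l$ values of $j$. Since $\sum e_i\le4/3$ and $\sigma_k^2p\le1$, the last two bounds sum over $j\ge k$ to at most $C/L$. $\Box$

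**Proof of Proposition 2.** We shall show that a smoothed version of $\theta$ has a derivative of nearly low rank, and then contradict Lemma 5.

Let $g(Y)=E[\theta|Y]$ and $D=2F/m^2$. The conditional Poincaré inequality gives
$$
\|\theta-g(Y)\|^2\le2sF/S=D.
$$
For $0\le t<s$ put $g_t=g*\gamma_{s-t}$ and $Y_t=X+\sqrt tG$. By Jensen's inequality, $\|\theta-g_t(Y_t)\|^2\le D$.

Expanding $g(Y)$ in Hermite polynomials, conditionally on $X$, shows that the numbers $d_i=s^i\|\nabla^ig_0(X)\|^2/(i!\,D)$ satisfy $\sum_{i\ge1}d_i\le1$. The $i$-th Hermite component in $G$ of $\nabla^jg_t(Y_t)$ has second moment
$$
\frac D{s^j}\cdot\frac{(i+j)!}{i!}\Big(\frac ts\Big)^id_{i+j}.\tag{14}
$$
Recall that $u/s=m^{-10}$. Denote the coordinates of $g$ by $g^\alpha$, and define
$$
\Xi(y,z)=\sqrt{s/D}\,\sum_\alpha z^\alpha\nabla g_u^\alpha(y),\qquad U=\Xi(Y_u,Z_0).
$$
By (14), $\|U\|\le1$ and $U=A_1Z_0+A_2G+R_0$, where $A_1$ has the columns $\sqrt{s/D}\,\nabla g_0^\alpha(X)$,
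$$
A_2=\sqrt{us/D}\,\sum_\alpha Z_0^\alpha\nabla^2g_0^\alpha(X),
$$
and $\|A_1\|^2\le1$, $\|A_2\|^2\le2m^{-10}$, $\|R_0\|^2\le3m^{-20}$.

We check that $A_1$ and $A_2$ map almost into the range of $P$. Let $\tilde X=\Sigma^{-1/2}(X-E[X|Y])$. Differentiation gives
$$
\nabla g^\alpha(Y)=s^{-1}\Sigma^{1/2}Cov(\theta^\alpha,\tilde X|Y),\qquad\nabla^2g^\alpha(Y)=s^{-2}\Sigma^{1/2}Cov(\theta^\alpha,\tilde X\tilde X^T|Y)\Sigma^{1/2}.
$$
The first covariance has squared norm at most $Var(\theta^\alpha|Y)$. By (A), applied to quadratic forms in $\tilde X$, the second has squared norm at most $4C_PVar(\theta^\alpha|Y)$. For any random matrix $M$, the Cauchy–Schwarz inequality and the definition of $P$ give
$$
\|(Id-P)E[\Sigma^{1/2}M|X]\|^2\le u\|M\|^2.
$$
Since $\nabla^jg_0(X)=E[\nabla^jg(Y)|X]$ and $\sum_\alpha E\,Var(\theta^\alpha|Y)\le D$, we conclude that
$$
\|(Id-P)A_1\|^2\le m^{-10},\qquad\|(Id-P)A_2\|^2\le Cm^{-20}.\tag{15}
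$$

Now apply Lemma 7 to $U$ twice. First take $\omega=(X,Z_0)$ and the Gaussian part $PA_2G$. Then take $\omega=X$ and the Gaussian part $PA_1Z_0$. We get
$$
\sum_{j\ge k}\sigma_j^2I(U;W_j|X,Z_0)\le Cm^{-19},\qquad\sum_{j\ge k}\sigma_j^2I(U;W_j|X)\le Cm^{-9}.\tag{16}
$$
Note that $I(G;W_j|X)\le I(U;W_j|X,Z_0)$. Lemma 5 therefore gives
$$
I(X;W_j)\le2KF+6m^{14}I(U;W_j|X,Z_0)+\Delta(\sigma_j/16)/K.\tag{17}
$$
Since $g_u=g_{3u}*\gamma_{2u}$, Nelson's hypercontractive inequality from $L^2$ to $L^4$ yields
$$
\rho_v\le\frac{2s}D\,E\big[|\partial_v\nabla g_{3u}(Y_{3u})|^2\,\big|\,X\big].
$$
By (14) it follows that $uE\int\rho_v\,\varrho(dv)\le1$. As $\sum_j\sigma_j^2\min(1,x/\sigma_j^2)^{3/2}\le Cx$, we obtain $\sum_j\sigma_j^2\Delta(\sigma_j/16)\le C$.

We have $I(U;W_j)=I(X;W_j)+I(U;W_j|X)$. Combining (16), (17) and the choice of $k$, we find that $\sum_{j\ge k}\sigma_j^2I(U;W_j)\le Cm^{-4}$. By Lemma 4, the sketch $\bar U=U_{k-3}$ satisfies
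$$
\|U-\bar U\|\le Cm^{-2},\qquad I(U;\bar U)\le C\sigma_k^{-2}\le Cm^4KF .
$$

Let $h^2=m^{20}/(KF)$. Split $PA_1=A^++A^-$ according to whether the singular values exceed $h$ or not. Lemma 6 and (8) give $\|E[A^-Z_0|\bar U]\|\le m^{-80}$. Since $\|PA_1Z_0-\bar U\|\le Cm^{-2}$ and $\|\bar U\|\le1$,
$$
\|A^-\|^2=E\langle PA_1Z_0,A^-Z_0\rangle\le Cm^{-2}\|A^-\|+m^{-80}.
$$
Together with (15), this shows that $A_1$ has nearly low rank:
$$
\|A_1-A^+\|^2\le Cm^{-4},\qquad E|A^+|_1\le1/h.\tag{18}
$$

Finally, observe $W=g_u(Y_u)+\sigma Z$ with $\sigma^2=1/(8K)$. By (14),
$$
g_u(Y_u)=g_0(X)+\sqrt{uD/s}\,A_1^TG+R',\qquad\|R'\|^2\le Dm^{-20}.
$$
Put $\beta=uD/(s\sigma^2)=16KFm^{-12}$. By (4) and (18),
$$
I(G;W|X)\le\sqrt\beta/h+C\beta m^{-4}+CKDm^{-20}\le CKFm^{-16}.
$$
By (5),
$$
2K\|\theta-E[\theta|W]\|^2\le4KD+I(X;W)+I(G;W|X).
$$
Apply Lemma 5 to $W$, now with $\Xi(y,z)=g_u(y)$. Hypercontractivity and (14) give
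$$
\Delta(\sigma)\le u\sigma^{-2}\|\nabla g_{3u}(Y_{3u})\|^2\le\beta.
$$
The finite quantity $I(X;W)$ cancels, and we are left with
$$
KF/m\le4KD+7m^{14}I(G;W|X)+\beta/K\le CKF/m^2 .
$$
By (8) we have $F>0$, so this is impossible when $m_0$ is large. $\Box$

We close with what separates Theorem 1 from the full infimum convolution conjecture. Tameness excludes exactly exponential tails. The vector $\zeta$ in Lemma 5 is only known to have Gaussian tails, and this is where the function $e^{t^2}$ in Definition 1 comes from. At the other end, the term $K\,Var_\nu(\nabla f)$ hides any improvement in directions lighter than Gaussian. We also do not know whether the one-dimensional bound $\Lambda(\theta)\le e^{|\theta|^2}-1$ already makes a log-concave measure $C$-tame. If it does, Theorem 1 applies to every log-concave measure whose marginals have tails at most $2e^{-t^r}$ for some $r>1$, with a constant depending only on $r$.
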